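\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\tBun}{\widetilde{\mathrm{Bun}}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathcal{O}}
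\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\bS}{\boldsymbol{\Sigma}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}

\begin{document}

\title{A ramified nonabelian Hodge correspondence for Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Donagi and Pantev for $GL_n$ with tame and wild ramification, in every rank and genus. Let $\sigma$ be a flat bundle on a punctured curve, with poles of arbitrary order and of generic formal type, whose Higgs bundle has a smooth spectral curve. The Fourier--Mukai transform of that Higgs bundle is a line bundle on a fiber of a twisted Hitchin system. We show that, after an explicit normalization, it corresponds under nonabelian Hodge theory to a simple holonomic twisted $D$-module, and that this module is a Hecke eigensheaf with eigenvalue $\sigma$.

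The proof constructs the eigensheaf and uses no case of the geometric Langlands correspondence. Its main step is the computation, at the punctures, of the Dolbeault limit of an averaging functor.
\end{abstract}

\maketitle
\tableofcontents

A flat bundle on a curve has a Higgs bundle, by nonabelian Hodge theory, and is expected to have a Hecke eigensheaf. Donagi and Pantev \cite{DP09} conjectured that the first determines the second in a concrete way. The Higgs bundle is a point of a Hitchin fiber, hence a line bundle on the dual fiber. This line bundle should be the spectral datum of the eigensheaf (see also \cite[\S1.1]{DPS24}). The closest earlier work is the following.

\begin{itemize}[itemsep=1pt]
\item Donagi and Pantev \cite{DP19} carried out their program in rank two on $\PP^1$ with five tame points.
\item Donagi, Pantev and Simpson \cite{DPS24} did so for unramified rank two bundles in genus two. By a comparison with Drinfeld's construction they also obtained the unramified conjecture for $SL_2$ in every genus.
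\item Eigensheaves have been constructed by other methods in the unramified case \cite{FGV02,Gai04,GaRa24}, in the tame case \cite{Dri87,Ari01,Hei04,Fae24}, and for rigid irregular connections \cite{Yun14,Zhu17}. These works do not determine the associated Higgs bundles.
\item Gauge theory predicts that the polar parts of the eigenvalue become twisting parameters on the moduli of bundles \cite{GW08,Wit08}. With the tame case in mind, Garc\'{\i}a-Raboso \cite{Gar15} introduced twisted Higgs fields and proved a twisted nonabelian Hodge correspondence on projective varieties. For vector bundles it concerns torsion gerbes, and the parabolic case was left open.
\end{itemize}

In this paper we treat the ramified problem in all ranks, including irregular singularities. The twistings that occur are in general not torsion, and the twisted objects have singularities. Three borrowed ideas enter the proof. The abelianization of Hecke operators is that of \cite{BeBr07,DP12}. The averaging functor is that of \cite{FGV02,Gai04}. The use of twistor $D$-modules \cite{Sab05,Moc11} and their $V$-filtrations to compute direct images of Higgs bundles is that of \cite{DPS16,DPS24}.

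Our hypotheses are that the group is $GL_n$, that the formal type is generic, and that the spectral curve is smooth. We determine the Higgs sheaf over the whole moduli stack. We do not compute its parabolic weights along the wobbly divisor, and we do not prove that the eigensheaf is unique.

The full statement, Theorem \ref{thm:main}, needs some preparation. In \S\ref{sec:intro} we give a version that involves only vector bundles, Theorem \ref{thm:weak}, and then describe the rest of the paper.

\section{Introduction}
\label{sec:intro}

\subsection{Ramified connections}
\label{sec:connections}

\subsubsection{}
Let $C$ be a smooth connected complex projective curve of genus $g_C$, with canonical bundle $K$ and a chosen square root $K^{1/2}$. Fix $n\geq2$ and a nonzero effective divisor $N=\sum_{s\in S}N_s\,s$ with support $S$. Put $C^\circ=C\setminus S$.

A \emph{formal type} is a collection $c=(c_{s,j})$ of polar parts $c_{s,j}\in(K(N)/K)_s$, for $s\in S$ and $1\le j\le n$. Let $a_{s,j}$ be obtained from $c_{s,j}$ by replacing its residue $r$ with $\frac{\sqrt{-1}}{2}\operatorname{Im}r$.

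\begin{definition}
The formal type $c$ is \emph{generic} if $\sum_{s,j}\res c_{s,j}=0$ and the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item For each $s$, with local coordinate $t$, the coefficients of $t^{-N_s}dt$ in $a_{s,1},\dots,a_{s,n}$ are pairwise distinct.
\item If $0<r<n$ and $I_s\subset\{1,\dots,n\}$ has $r$ elements for every $s$, then $\sum_s\sum_{j\in I_s}\res c_{s,j}$ is not real.
\end{enumerate}
\end{definition}

Throughout, $c$ is generic and $\sigma$ is an algebraic flat bundle on $C^\circ$ \emph{of formal type $c$}: at each $s$ it is formally isomorphic to $\bigoplus_j(\CC((t)),d+c_{s,j})$. The tame points are those with $N_s=1$.

The sum of the residues of a flat bundle is always an integer, and each residue matters only modulo $\ZZ$. So the vanishing of the sum is just a normalization. The same remark applied to a flat subbundle shows, by (G2), that $\sigma$ is irreducible.

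\subsubsection{}
\label{sec:curveNAH}
Nonabelian Hodge theory on curves \cite{Sim90,BB04,Moc11} attaches to $\sigma$ a Higgs bundle $(V^\circ,\theta)$ on $C^\circ$, with a harmonic metric and purely imaginary residues.\footnote{We use the normalization of twistor $D$-modules, in which the irregular parts on the two sides agree. It differs from that of \cite{BB04} by a rescaling of the irregular values at fixed Stokes data; see \cite[\S1.2]{Moc11}.} Near $s$ it is a sum of $n$ eigenlines. On the $j$th one the eigenvalue $\theta_j$ has polar part $a_{s,j}$, and there is a holomorphic frame whose norm has order of growth $|t|^{\operatorname{Re}\res c_{s,j}}$. These frames extend $V^\circ$ to a bundle $V_\sigma$ on $C$ of degree $-\sum\operatorname{Re}\res c_{s,j}=0$.

Let $\pi:\Sigma\to C$ be the spectral curve of $\theta$ in the total space of $K(N)$. It is \'etale over $S$, and we write $p_{s,j}$ for the point over $s$ on the sheet $\theta_j$. \emph{We assume that $\Sigma$ is smooth.} By (G2) and the residue theorem it is connected. Its genus $g$ satisfies
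\[
2g-2=n(2g_C-2)+n(n-1)\deg K(N).
\]
We have $V_\sigma=\pi_*\cL$ for a line bundle $\cL$ of degree $\binom n2\deg K(N)$ \cite{BNR89}. Put
\begin{equation}\label{eq:kappa}
\kappa=\pi^*K^{(n-1)/2}\Big(\sum_{s,j}N_s(n-j)\,p_{s,j}\Big),\qquad \M=\cL\otimes\kappa^{-1}.
\end{equation}
Then $\deg\M=0$. Let $J^e=\Pic^e(\Sigma)$, and let $m:J^{e-1}\times\Sigma\to J^e$ be the map $(L,y)\mapsto L(y)$. The \emph{Fourier--Mukai transform} of $\M$ consists of the line bundles $\G_e\in\Pic^0(J^e)$ characterized by
\begin{equation}\label{eq:FM}
m^*\G_e\cong\G_{e-1}\boxtimes\M .
\end{equation}

\subsection{Twisted connections and twisted Higgs fields on the moduli of bundles}

\subsubsection{Twisted connections.}
Let $\Bun$ be the stack of rank $n$ bundles $E$ on $C$ with a flag $F_1\subset\dots\subset F_n=E|_N$ whose graded pieces are invertible $\O_N$-modules. It is smooth of dimension $n^2(g_C-1)+\binom n2\deg N=g-1$. Let $\Bun^e$ be the component where $\deg E=e-\binom n2\deg K(N)$.

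A \emph{level structure} is such a flag together with a generator of each $F_j/F_{j-1}$. Bundles with level structure form a torsor $\tBun\to\Bun$ under the commutative group $\TT=(\O_N^\times)^n$. A formal type is a linear form on $\operatorname{Lie}\TT$, by $\langle c,h\rangle=\sum_{s,j}\res(c_{s,j}h_j)$. It defines a multiplicative flat line bundle $\E_c=(\O_\TT,d+\langle c,d\log\rangle)$ on $\TT$.

\begin{definition}
A \emph{twisted module} is a holonomic $D$-module $M$ on $\tBun$ with an associative isomorphism $\mathrm{act}^*M\cong\E_c\boxtimes M$. It is \emph{semisimple} if its pullback to every smooth quasi-projective chart of $\tBun$ is semisimple.
\end{definition}

Choose local sections of the torsor, with transition functions $h_{\alpha\beta}$. A twisted module then becomes a collection of $D$-modules whose connections differ by $\langle c,d\log h_{\alpha\beta}\rangle$. In the language of \cite{Gar15}, it lives on the flat gerbe $(1,\langle c,d\log h_{\alpha\beta}\rangle,0)$. The matching Higgs gerbe will be $(1,\langle a,d\log h_{\alpha\beta}\rangle,0)$.

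\subsubsection{Twisted Higgs fields.}
A covector on $\tBun$ is a map $\phi:E\to E\otimes K(N)$ preserving the flag. We fix signs as follows. If a local basis adapted to the level structure is multiplied by $1+\epsilon X$, with $X$ meromorphic, the resulting tangent vector pairs with $\phi$ to give $\sum\res\tr(\phi X)$. The moment map $\mu$ of $\TT$ then records the action of $\phi$ on the graded pieces.

We call $\phi$ a \emph{twisted Higgs field} if $\mu(\phi)=a$, and we put $\Higgs=\mu^{-1}(a)/\TT$. This is the twisted cotangent stack of $\Bun$ defined by the Higgs gerbe above.

The characteristic polynomials of twisted Higgs fields lie in an affine space $\B$ modeled on
\[
\bigoplus_{i=1}^nH^0\big(C,K(N)^i(-N)\big)\cong H^0(\Sigma,K_\Sigma).
\]
Thus $\dim\B=g$, and we take $\Sigma$ as the origin. Let $\B^\circ$ be an open neighborhood of the origin over which the family $\bS$ of spectral curves is smooth, and let $P\to\B^\circ$ be its relative Picard scheme. By (G1) the flag is determined by $\phi$. So over $\B^\circ$ the stack $\Higgs$ is the Picard stack of $\bS$, through $E=\pi_*L$ \cite{BNR89}. We identify sheaves on it on which scalars act trivially with sheaves on $P$. One of them is the pullback from $\Bun$ of the line bundle
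\[
\Theta=\det R\Gamma\big(C,E\otimes K^{1/2}\big)^{-n}\otimes\det R\Gamma\big(C,\det E\otimes K^{1/2}\big).
\]

\subsubsection{The correspondence on the very stable locus.}
Let $\Hk$ be the stack of inclusions $E\subset E'$ with cokernel of length one at a point $x\in C^\circ$, and with a common level structure. Put $p=E'$ and $q=(E,x)$. Both $q$ and $(p,x)$ are $\PP^{n-1}$-bundles over $\tBun\times C^\circ$. The Hecke functor is $\sH=q_+p^*$, where $p^*$ is the exact pullback. A \emph{Hecke eigensheaf with eigenvalue $\sigma$} is a collection of twisted modules $M_e$ on $\Bun^e$, $e\in\ZZ$, with
\[
\sH(M_e)\cong M_{e-1}\boxtimes\sigma .
\]
A point of $\Bun$ is \emph{very stable} if it has no nonzero nilpotent $\phi$ with $\mu(\phi)=0$.

\begin{theorem}\label{thm:weak}
There is a Hecke eigensheaf $(\F_e)$ with eigenvalue $\sigma$ in which every $\F_e$ is simple. Over the very stable locus $\F_e$ is a twisted flat bundle. Its twisted Higgs bundle there is the direct image of the line bundle $\Theta\otimes\G_e$ from the Hitchin fiber over $\Sigma$.
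\end{theorem}

This can be read starting from the Higgs side, as in \cite{DP09}. Any degree zero line bundle $\M$ on any smooth curve in $\B$ gives a stable parabolic Higgs bundle of parabolic degree zero. It therefore comes from some $\sigma$, by \cite{Sim90,BB04}.

\subsection{Outlook}

\subsubsection{}
Two difficulties keep us from working on the very stable locus and over $C^\circ$ alone.
\begin{itemize}[itemsep=1pt]
\item To produce a flat bundle directly from the Higgs bundle, one must resolve the boundary of that locus and find a parabolic structure with vanishing Chern classes. This is the hard computation in \cite{DP19,DPS24}.
\item The Hecke equation over $C^\circ$ sees $\M$ only up to divisors supported at the $p_{s,j}$. We need to control the Hecke correspondence as $x$ approaches a puncture, although the level structures at a wild point do not form a proper variety.
\end{itemize}
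We avoid the first by building the eigensheaf through operations that preserve harmonic metrics. The second is dealt with in Proposition \ref{prop:punctures}.

\subsubsection{Organization of this paper.}
In \S\ref{sec:hecke} we partially extend the Hecke correspondence across $S$ and compute its action on twisted Higgs fields. In \S\ref{sec:hodge} we state the results of Sabbah and Mochizuki that we need and deduce a twisted version. The averaging functor and the main theorem appear in \S\ref{sec:corr}, and the proof occupies \S\ref{sec:proof}.

\subsubsection{A remark about topologies.}
All $D$-modules and coherent sheaves are algebraic. We use analytic local rings only to compare stalks, which is harmless because they are faithfully flat over the algebraic ones.

\section{Abelianizing the Hecke correspondence}
\label{sec:hecke}

\subsection{Charts at the punctures}

\subsubsection{}
Let $Z\to\tBun$ be a smooth chart, $z\in Z$ and $s\in C$. Put $\nu=N_s$, with $\nu=0$ if $s\notin S$. Let $t$ be a coordinate vanishing at $s$, and represent polar parts at $s$ by polynomials in $t^{-1}$, without constant term, times $dt$. We write $x$ both for a variable point of $C$ and for its coordinate.

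On a small neighborhood $X$ of $(z,s)$ in $Z\times C$, choose a basis $e_1,\dots,e_n$ of $E$ adapted to the level structure. For each $j$ let $U_j=X\times\mathbb{A}^{n-1}$, with coordinates $u_i$ for $i<j$ and $v_i$ for $i>j$. Put
\begin{equation}\label{eq:chart}
f=e_j+\sum_{i<j}u_ie_i+t^\nu\sum_{i>j}v_ie_i,\qquad e_j'=\frac{f}{t-x},\qquad e_i'=e_i\quad(i\ne j).
\end{equation}
Let $E'\supset E$ be the modification at $x$ with basis $e'$. Give it the level structure defined by $e'$ at $s$, and that of $E$ at the other points of $S$. This defines $p_j:U_j\to\tBun$, including along $x=0$.

For $x\neq0$, let $\gamma_j(x)\in\TT$ have entry $t-x$ in position $(s,j)$ and $1$ elsewhere. Over $x\neq 0$, the chart $U_j$ is the affine chart of $\Hk$ with homogeneous coordinates $[u:1:x^\nu v]$. We have
\begin{equation}\label{eq:gamma}
p=\gamma_j(x)\cdot p_j,\qquad \gamma_j^*\E_c=\big(\O,\,d+c_{s,j}(x)\big).
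\end{equation}
The first formula holds because $e_j\equiv(t-x)e_j'$ in the $j$th graded piece. The second is the identity $\res_{t=0}\big(c_{s,j}(t)\,dx/(x-t)\big)=c_{s,j}(x)$.

\begin{lemma}\label{lem:chart}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item The map $(p_j,x):U_j\to\tBun\times C$ is smooth.
\item Let $\phi'$ be a twisted Higgs field on $E'$. The covector $p_j^*\phi'$ vanishes along the fibers of $U_j\to X$ if and only if $\phi=\phi'|_E$ is a twisted Higgs field on $E$. It is then the pullback of the covector $\big(\phi,(\phi'_{jj}-a_{s,j})(x)\big)$ on $X$.
\item Let $R_j\subset U_j\times_{\tBun}\mu^{-1}(a)$ be the subscheme defined by these $n-1$ equations, and suppose $s\in S$. Along $x=0$, the map $(\phi,x):R_j\to\mu^{-1}(a)\times_{\tBun}X$ is bijective and a local analytic isomorphism. Its inverse enlarges the $j$th eigenline of $\phi$ at $x$.
\end{enumerate}
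\end{lemma}

\begin{proof}
(a) An infinitesimal change of the adapted basis can be absorbed in $(u,v)$. Indeed, divide $f$ by its $j$th coefficient in the new basis, which is $1$ modulo $t^\nu$. The result has the form \eqref{eq:chart} with coefficients $u_i(t)$, $v_i(t)$. Replacing them by their values at $x$ changes $f/(t-x)$ by a section of $E$ lying in $F_{j-1}$ modulo $t^\nu$. This changes neither $E'$ nor its level structure.

Now every first-order deformation of $E'$ is obtained by regluing at a point away from $S$ and $x$, since the complement of that point is affine. Reglue $E$ in the same way and lift to $Z$. By the previous paragraph this gives a tangent vector to $U_j$ that fixes $x$ and induces the given deformation. As $x$ can be varied freely, (a) follows.

(b) Write $\phi'(e_i')=\sum_k\phi'_{ki}e'_k$, and trivialize $K$ by $dt$. The entry $\phi'_{ki}$ is holomorphic for $k>i$. Differentiating $e_j'$ and adding the residues at $0$ and $x$ gives
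\[
p_j^*\phi'(\partial_{u_i})=\phi'_{ji}(x),\qquad
p_j^*\phi'(\partial_{v_i})=(t^\nu\phi'_{ji})(x),\qquad
p_j^*\phi'(\partial_x)=(\phi'_{jj}-a_{s,j})(x).
\]
Replacing $e_j$ by $f$ gives another adapted basis of $E$. In it, the off-diagonal entries of row $j$ of $\phi'$ are divided by $t-x$, and those of column $j$ are multiplied by $t-x$. So $\phi$ is a twisted Higgs field exactly when the first $n-1$ quantities vanish. Testing against regluings, as in (a), shows that the component along $Z$ is then $\phi$.

(c) Work over an analytic germ on which $x$ vanishes at the origin. By (G1), $\phi$ has a unique $j$th eigenvector of the form
\[
\varepsilon_j=e_j+\sum_{i<j}u_i(t)e_i+t^\nu\sum_{i>j}v_i(t)e_i .
\]
Suppose $\phi$ extends to a twisted Higgs field on $E'$. The latter has an eigenvector $\varepsilon'_j$ of the same form in the basis $e'$. Comparing coefficients of $e_j$ gives $(t-x)\varepsilon_j'=\varepsilon_j$, which forces $u_i=u_i(x)$ and $v_i=v_i(x)$. Conversely, for these values $\varepsilon_j/(t-x)$ and the other $\varepsilon_i$ form a basis of $E'$ adapted to its flag, so $\phi$ does extend.
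\end{proof}

\begin{lemma}\label{lem:compactify}
Let $s\in S$. There is a smooth variety $Y$, projective over $X$ and equal to $\Hk$ over $x\ne0$, which contains every $U_j$ as an open subset. The $U_j$ are pairwise disjoint over $x=0$.
\end{lemma}

\begin{proof}
Over $x\neq0$, map $X\times\PP^{n-1}$ to $X\times(\PP^{n-1})^n$, with $k$th component
\[
[z_1:\dots:z_k:x^{-\nu}z_{k+1}:\dots:x^{-\nu}z_n].
\]
On $U_j$ all components extend across $x=0$, and the $j$th one is the open embedding $[u:1:v]$. So $U_j$ is the open subset of the closure of the image where the $j$th coordinate of the $j$th factor is nonzero. For $k>j$, the $k$th coordinate of the $k$th factor is $x^\nu v_k$ on $U_j$, which gives disjointness. Take a projective resolution of the closure that is an isomorphism over its smooth locus.
\end{proof}

We will need no information about the rest of $Y$. In particular, $Y$ need not map to $\Bun$.

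\subsection{The Hecke operator on Higgs sheaves}

\subsubsection{}
A morphism $f:Y\to Z$ of smooth varieties gives maps $df:Y\times_ZT^*Z\to T^*Y$ and $\pr:Y\times_ZT^*Z\to T^*Z$. For coherent sheaves on cotangent bundles, put
\[
f^*\cH=df_*\pr^*\cH\quad(f\text{ smooth}),\qquad
f_+\cH=R\pr_*\big(L\,df^*\cH\otimes\omega_{Y/Z}\big)\quad(f\text{ projective}).
\]
Where $f$ is smooth, $L\,df^*$ is computed by the Koszul complex on the fiber components of the covector, placed in nonpositive degrees.

Extend $m$ to $P\times_{\B^\circ}\bS\to P$, and extend $\kappa$ to $\bS$ by \eqref{eq:kappa}. For a point $(L,y)$ put $x=\pi(y)$, $E=\pi_*L$, $E'=\pi_*L(y)$ and $\ell=(E'/E)\otimes K_x$. Define a line bundle on $P\times_{\B^\circ}\bS$ by
\[
\omega=\ell^{\,n}\otimes\det E_x^{-1}\Big(\sum_{s,j}N_s(n-j)\,p_{s,j}\Big).
\]

\begin{proposition}\label{prop:classical}
Let $\cH$ be a coherent sheaf on $\Higgs$ on which scalars act trivially.
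\begin{enumerate}[label=\textup{(\alph*)}]
\item The complex $q_+p^*\cH$ on $\Higgs\times T^*C^\circ$ is supported at triples $(\phi,x,\xi)$ such that $\xi$ is an eigenvalue of $\phi(x)$, and such that $\phi$ has the same spectral curve as a point of $\operatorname{supp}\cH$.
\item Over $\B^\circ$ it is the sheaf $m^*\cH\otimes\omega$, restricted to the part of $P\times_{\B^\circ}\bS$ over $C^\circ$. The Koszul complex of $p_j^*\cH$ for $U_j\to X$, tensored with $\omega_{U_j/X}$, is likewise a resolution of $m^*\cH\otimes\omega$ near $y=p_{s,j}$.
\item $m^*\Theta\otimes\omega\cong\Theta\otimes\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Lemma \ref{lem:chart}(b) with $\nu=0$.

Over $\B^\circ$, an invariant quotient of length one of $\pi_*L'$ is a point of the spectral curve. So the vanishing locus of the Koszul differential is the pullback of $P\times_{\B^\circ}\bS$ to the chart. By Lemma \ref{lem:chart}(c) this remains true at the punctures. This locus has codimension $n-1$ and is smooth over the space of pairs $(\phi',x)$, as is the ambient space. The Koszul complex is therefore a resolution, whatever $\cH$ is.

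The relative canonical bundle of $q$ is $\ell^n\otimes\det E_x^{-1}$, and the generator $f^n/(e_1\wedge\dots\wedge e_n)$ corresponds to $\pm\,du\wedge d(x^\nu v)=\pm\,x^{\nu(n-j)}du\wedge dv$. So $\omega_{U_j/X}$ restricts to $\omega$, and (b) follows.

Passing from $E$ to $E'$ multiplies the two determinants in $\Theta$ by $\ell\otimes K_x^{-1/2}$ and by $\det E_x\otimes K_x^{-1/2}$, respectively. This gives (c).
\end{proof}

\section{Hodge theory}
\label{sec:hodge}

\subsection{The Higgs sheaf of a semisimple module}

\subsubsection{}
Let $Z$ be a smooth quasi-projective variety and $M$ a semisimple holonomic $D$-module on it. Extend $M$ minimally to a smooth projective compactification. By \cite[Theorem 19.4.1]{Moc11}, taking the fiber at $\lambda=1$ is an equivalence from polarizable purely imaginary wild pure twistor $D$-modules of weight zero to semisimple holonomic modules. Let $\Dol M$ be the fiber at $\lambda=0$ of the twistor module of $M$, restricted to $Z$. It is a coherent sheaf on $T^*Z$, algebraic by GAGA, and $\Dol$ is an additive functor.

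The \emph{characteristic cycle} of such a sheaf is the cycle of its associated graded for a good filtration. The following theorem collects the results we quote.

\begin{theorem}[Sabbah, Mochizuki]\label{thm:package}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $M$ is a flat bundle, $\Dol M$ is the Higgs bundle of its wild harmonic bundle. On flat bundles, $\Dol$ commutes with duals, tensor products and pullbacks.
\item Smooth pullbacks and external products preserve semisimplicity and commute with $\Dol$.
\item If $f$ is projective, every $H^if_+M$ is semisimple, and $\Dol(H^if_+M)\cong H^if_+\Dol M$.
\item $M$ and $\Dol M$ have the same characteristic cycle. In particular, the support of $\Dol M$ has dimension $\dim Z$ if $M\ne0$.
\item Let $x$ belong to a system of coordinates on $Z$, with dual fiber coordinate $\xi$. Suppose $M$ has no constituent supported on $x=0$. Then $\Dol M$ contains a subsheaf $V$, coherent over the algebra generated by $\O_Z$, $x\xi$ and the other fiber coordinates, such that
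\begin{itemize}
\item $V$ has no $x$-torsion, generates $\Dol M$, and equals it where $x\neq0$; and
\item every section killed by a nonzero element of $\CC[\xi]$ lies in $V$.
\end{itemize}
If $Z$ is a curve, the part of $V$ on which the Higgs field is logarithmic consists of the sections of norm $O(|x|^{-1+\epsilon})$ for some $\epsilon>0$.
\end{enumerate}
\end{theorem}

We indicate how these statements are obtained from the references. Part (i) comes from \cite[Theorem 19.1.3]{Moc11}, which says that a pure module with strict support is determined by its generic harmonic bundle. Smooth pullbacks and external products of pure modules are pure \cite[\S\S11.3--11.4 and Chapter 14]{Moc15}, and the same theorem identifies them; this is (ii).

Part (iii) is \cite[Theorem 18.1.1]{Moc11}. The direct images have no $\lambda$-torsion, so their formation commutes with setting $\lambda=0$. A constant twist brings them back to weight zero. Part (iv) is the constancy in $\lambda$ of the characteristic cycle of a strict holonomic module \cite[\S1.2]{Sab05}.

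In (v), $V$ is the fiber at $\lambda=0$ of the step $V_{<0}$ of the $V$-filtration. The two properties follow from strict specializability and strict $S$-decomposability \cite[\S\S3.3--3.5]{Sab05}. For the second one, note that $\xi:\operatorname{gr}^V_\beta\to\operatorname{gr}^V_{\beta+1}$ is bijective for $\beta\ge0$. The description by growth is part of the construction of the minimal extension \cite[Chapter 12]{Moc11}.

\subsubsection{}
\label{sec:coherence}
Each isomorphism in (i)--(iii) is the fiber at $\lambda=0$ of an isomorphism of twistor modules, and the latter is determined by its fiber at $\lambda=1$. A diagram built from these isomorphisms therefore commutes whenever the corresponding diagram of $D$-modules does.

\subsection{The twisted case}

The harmonic bundle of $\E_c$ is explicit. The group $\TT$ is a product of copies of $\GG_m$ and $\GG_a$. The connection $d+r\,dw/w$ on $\GG_m$ has Higgs field $\frac{\sqrt{-1}}2\operatorname{Im}r\,dw/w$, with a frame of norm $|w|^{\operatorname{Re}r}$. The connection $d+r\,dw$ on $\GG_a$ has Higgs field $r\,dw$, with a frame of norm one. These frames are multiplicative, and they identify $\Dol\E_c$ with $(\O_\TT,\langle a,d\log\rangle)$.

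\begin{proposition}\label{prop:twisted}
The functor $\Dol$ extends to a functor from semisimple twisted modules to coherent sheaves on $\Higgs$ on which scalars act trivially. The same holds on $\tBun\times C$ and $\tBun\times C^\circ$, and the isomorphisms of Theorem \ref{thm:package} respect the twistings.

For a morphism $\gamma:U\to\TT$ from a smooth variety, $\Dol$ takes the isomorphism $\mathrm{act}_\gamma^*M\cong\gamma^*\E_c\boxtimes M$ on $U\times\tBun$ to the one given by the $\TT$-equivariance of $\Dol M$ and the frame of $\Dol\E_c$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:package}(ii) to the two projections $Z\times_{\tBun}Z\to Z$ of a chart. It shows that $\Dol(M|_Z)$ is supported scheme-theoretically on the pullback of $T^*\tBun$, and it provides a descent datum. Apply it next to the action map. It shows that the support lies scheme-theoretically in $\mu^{-1}(a)$, and it provides an equivariant structure. The cocycle conditions and compatibilities hold by \S\ref{sec:coherence}.

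The pullback along $\gamma$ of the twistor lift of the action isomorphism is a lift of the pulled back isomorphism. So the last assertion also follows from \S\ref{sec:coherence}.

Finally, take for $\gamma$ the inclusion of the scalars $\GG_m\subset\TT$. They act trivially on $\tBun$, and $\gamma^*\E_c=(\O,d)$ because the residues add up to zero. The action isomorphism is then an automorphism of $\O_{\GG_m}\boxtimes M$ that is the identity at $1$, hence everywhere. So scalars act trivially on $\Dol M$.
\end{proof}

Since $\dim\Bun=g-1$, a subset of $P$ of dimension $k$ gives a subset of $T^*Z$ of dimension $\dim Z+k-g$. So a semisimple twisted module whose Higgs sheaf is supported on a subset of $P$ of dimension less than $g$ is zero.

\section{The ramified correspondence}
\label{sec:corr}

\subsection{Averaging}

Let $M$ be a semisimple twisted module on a component of $\Bun$. Let $\Y(M)$ be the minimal extension of $H^0\sH(M)\otimes\sigma^\vee$ to $\tBun\times C$, and put
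\[
A^i(M)=H^i\pr_+\Y(M)\quad(i=-1,0,1),\qquad B(M)=A^1(M),
\]
where $\pr$ is the projection to $\tBun$. These are semisimple twisted modules, and they lower the index $e$ by one. They form a ramified version of the averaging functor of \cite{FGV02}. The functor $B$ extracts the multiplicity of $\sigma$ in the Hecke transform, and this forces its Higgs sheaf onto one Hitchin fiber.

\begin{lemma}\label{lem:support}
We have $A^{-1}(M)\cong B(M)$, and $B(M)\boxtimes\sigma$ embeds in $H^0\sH(M)$. The sheaf $\Dol B(M)$ is supported scheme-theoretically on the Hitchin fiber over $\Sigma$.
\end{lemma}

\begin{proof}
By adjunction, $A^{-1}(M)\boxtimes\O_C$ is the largest submodule of $\Y(M)$ pulled back from $\tBun$, and $A^1(M)\boxtimes\O_C$ is the largest such quotient. They agree by semisimplicity. We obtain a map $B(M)\boxtimes\sigma\to H^0\sH(M)$. As $\sigma$ is simple, its kernel has the form $B'\boxtimes\sigma$. Then $B'\boxtimes\O$ maps to zero in $\Y(M)$ over $C^\circ$, so $B'=0$.

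On every chart, $\Dol B(M)\boxtimes\Dol\sigma$ is thus a direct summand of $\Dol H^0\sH(M)$. By Proposition \ref{prop:classical}(a), the spectral curve of each point in the support of $\Dol B(M)$ contains $\Sigma$, and so equals it.

Let $\chi_b$ be the characteristic polynomial given by $b\in\B$. By Proposition \ref{prop:classical}(b), $\chi_b(x,\xi)$ kills $\Dol H^0\sH(M)$ over $\B^\circ$. Hence, for every $y\in\Sigma$ over $C^\circ$, the linear function $b\mapsto\chi_b(y)$ kills $\Dol B(M)$. The only common zero of these functions is the origin, so they generate its ideal.
\end{proof}

It remains to find an $M$ for which $\Dol B(M)$ has rank exactly one. We will start from a module supported on a single bundle and apply $A^0$ exactly $g$ times.

\subsection{Recapitulation: statement of the main theorem}

\begin{theorem}\label{thm:main}
Let $c$ be a generic formal type, and let $\sigma$ be a flat bundle on $C^\circ$ of formal type $c$ whose spectral curve $\Sigma$ is smooth.
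\begin{enumerate}[label=\textup{(\alph*)}]
\item There are simple twisted modules $\F_e$ on $\Bun^e$, $e\in\ZZ$, such that $\Dol\F_e$ is the line bundle $\Theta\otimes\G_e$ on the Hitchin fiber over $\Sigma$.
\item They form a Hecke eigensheaf with eigenvalue $\sigma$. More generally, $\sH_k(\F_e)\cong\F_{e-k}\boxtimes\Lambda^k\sigma$ for $1\le k\le n$, where $\sH_k$ is the Hecke functor of modifications $E\subset E'\subset E(x)$ of length $k$.
\item If $(M_e)$ is any semisimple Hecke eigensheaf with eigenvalue $\sigma$, there is an $r\geq 0$ such that $\Dol M_e\cong(\Theta\otimes\G_e)^{\oplus r}$ for all $e$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:weak} is a consequence. The moment map and the coefficients of the characteristic polynomial are homogeneous functions, and they are constant on the support of $\Dol\F_e$. So they vanish on its characteristic cycle. By Theorem \ref{thm:package}(iv), the characteristic variety of $\F_e$ over the very stable locus lies in the zero section. There $\F_e$ is a flat bundle, and Theorem \ref{thm:package}(i) applies.

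\section{The proof}
\label{sec:proof}

\subsection{Across the punctures}

\subsubsection{}
Fix $s\in S$, and let $W_j$ be the minimal extension across $s$ of $\gamma_j^*\E_c\otimes\sigma^\vee$. Put $\cL'=\cL^{-1}\otimes K_\Sigma\otimes\pi^*K^{-1}$, so that $\pi_*\cL'=V_\sigma^\vee$.

\begin{lemma}\label{lem:W}
Near $T_s^*C$, the sheaf $\Dol W_j$ is a line bundle on the curve $\xi=a_{s,j}-\theta_j$. The frame of $\Dol\E_c$ identifies it with $\cL'$ near $p_{s,j}$.
\end{lemma}

\begin{proof}
Off $s$, the support of $\Dol W_j$ consists of the sheets $\xi=a_{s,j}-\theta_k$. The sheet $k=j$ is holomorphic at $s$. By (G1), each of the others has a pole of order exactly $N_s$, so it misses $T_s^*C$ and contributes $N_s\,[T_s^*C]$ to the characteristic cycle.

By \eqref{eq:gamma}, $W_j$ has formal type $(c_{s,j}-c_{s,k})_k$. The multiplicity of $T_s^*C$ in a minimal extension is the rank, plus the irregularity, minus the dimension of the space of formal horizontal sections. Here that is
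\[
n+(n-1)(N_s-1)-1=(n-1)N_s .
\]
The sheets thus account for the whole characteristic cycle. By Theorem \ref{thm:package}(iv), the $x$-torsion of $\Dol W_j$ has finite support. It is then killed by a polynomial in $\xi$, so it lies in $V$, and so it is zero.

Hence $\Dol W_j$ is a line bundle on the sheet $k=j$, generated by $V$. The frame of $\Dol\gamma_j^*\E_c$ has norm $|x|^{\operatorname{Re}\res c_{s,j}}$. By \S\ref{sec:curveNAH}, its product with a frame of $\cL'$ at $p_{s,j}$ has order of growth zero. By Theorem \ref{thm:package}(v) this product is a generator.
\end{proof}

\subsubsection{}
Let $\Xi$ be the complement in $\bS\times_C\Sigma$ of the loci $(p_{s,j},p_{s,k})$ with $j\ne k$. For $(y,y')\in\Xi$, the difference $y-y'$ is a section of $K$ and not merely of $K(N)$. It tends to infinity at the removed loci. So
\[
\rho:P\times_{\B^\circ}\Xi\to P\times T^*C,\qquad (L,y,y')\mapsto(L,y-y'),
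\]
is finite.

\begin{proposition}\label{prop:punctures}
Let $M$ be a semisimple twisted module on $\Bun^e$. On a neighborhood of the product of $J^{e-1}$ with the zero section of $T^*C$,
\[
\Dol\Y(M)\cong\rho_*\big(m^*\Dol M\otimes\omega\otimes\cL'\big),
\]
where $\cL'$ is pulled back from the factor $\Sigma$.
\end{proposition}

\begin{proof}
Over $C^\circ$ we have $\Y(M)=H^0q_+(p,x)^*(M\boxtimes\sigma^\vee)$. There, Theorem \ref{thm:package} and Proposition \ref{prop:classical}(b) give the isomorphism over all of $\B^\circ$.

We must show that it extends to an isomorphism of stalks at each point $\zeta=(z^*,s,\xi=0)$ of $T^*Z\times T^*C$, where $s\in S$ and $z^*$ lies over $J^{e-1}$. Let $D$ and $G$ be the analytic stalks at $\zeta$ of the left and right hand sides. Let $(O,\mathfrak m)$ be the analytic local ring of $T^*Z\times C$ at $(z^*,s)$.

Write $\phi_j$ for the $j$th eigenvalue of $\phi$ near $s$. Then $G=\bigoplus_jG_j$, where $G_j$ is supported on the sheet $\xi=\phi_j(x)-\theta_j(x)$. The function $\phi_j-\theta_j$ is holomorphic and vanishes at $(z^*,s)$. Therefore
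\begin{equation}\label{eq:xi}
G\text{ is finite over }O,\qquad \xi G\subset\mathfrak mG .
\end{equation}
Also $G$ has no $x$-torsion, because $(L,y)\mapsto(L(y),x)$ is flat.

\emph{Step 1: $G$ is a direct summand of $D$.}
Take $q:Y\to X$ as in Lemma \ref{lem:compactify}, and let $\mathcal K$ be the minimal extension of $(p,x)^*(M\boxtimes\sigma^\vee)$ to $Y$. By semisimplicity, $H^0q_+\mathcal K$ is the sum of $\Y(M)$ and a module supported on $x=0$. So the stalk $D'$ of $\Dol H^0q_+\mathcal K$ at $\zeta$ is the sum of $D$ and an $x$-torsion module.

We compute $D'$ in a second way, by Theorem \ref{thm:package}(iii). By \eqref{eq:gamma} and Lemma \ref{lem:chart}(a),
\[
\mathcal K|_{U_j}\cong(p_j,x)^*(M\boxtimes W_j).
\]
Consider the complex $L\,dq^*\Dol\mathcal K\otimes\omega_{Y/X}$. Its support is proper over $T^*X$. By Lemma \ref{lem:chart}(b,c), the fiber of this support over $\zeta$ meets $U_j$ in at most one point, which is therefore isolated in the fiber. Over a small analytic neighborhood of $\zeta$, the part of the support through that point is open and closed. It contributes a direct summand to $D'$.

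By Proposition \ref{prop:classical}(b) and Lemma \ref{lem:W}, this summand is $G_j$. By the last assertion of Proposition \ref{prop:twisted}, the identification agrees over $x\ne0$ with the one we started from. The points obtained for different $j$ are distinct, and over $x\neq0$ these $n$ summands account for everything. So $D'$ is also the sum of $G$ and an $x$-torsion module.

Comparing the two decompositions gives maps $G\to D\to G$ that extend the identification over $x\ne0$. Their composite is the identity, because $G$ has no $x$-torsion. Thus $D=G\oplus T$ with $T$ an $x$-torsion module.

\emph{Step 2: $T=0$.}
Let $V\subset\Dol\Y(M)$ be given by Theorem \ref{thm:package}(v). View it as a coherent sheaf on $T^*Z\times C\times\mathbb A^1$, the last coordinate being $x\xi$. Let $V_0$ be its analytic stalk at $(z^*,s,0)$. The image of the natural map $V_0\to D$ generates $D$ over $O\{\xi\}$.

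We claim that the composite $V_0\to G$ is bijective. Over $x\ne0$, the sheaf $V$ is supported on the sheets $\xi=\phi_j-\theta_k$. For $j\ne k$ the function $x(\phi_j-\theta_k)$ stays away from zero, by (G1). Only the sheets with $j=k$ come near $(z^*,s,0)$. So a germ with zero image in $G$ vanishes where $x\neq0$. It is then zero, since $V$ has no $x$-torsion. Surjectivity follows from \eqref{eq:xi} and Nakayama's lemma, because the image of $V_0$ spans $G/(\mathfrak m,\xi)G=G/\mathfrak mG$.

It follows that the vector space
\[
D/(\mathfrak m,\xi)D=G/\mathfrak mG\ \oplus\ T/(\mathfrak m,\xi)T
\]
is a quotient of $V_0/\mathfrak mV_0\cong G/\mathfrak mG$. These spaces are finite dimensional, so $T/(\mathfrak m,\xi)T=0$. By Nakayama's lemma, $T=0$.
\end{proof}

\subsubsection{}
For a complex $\cH$ on $P$, define
\[
\sA(\cH)=R\pr_*\Big(m^*\cH\otimes\omega\otimes\cL'\otimes\big[\O_\Xi\xrightarrow{\ y-y'\ }K\big]\Big),
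\]
with the last complex in degrees $-1$ and $0$. Its support is proper over $P$. From now on we shrink $\B^\circ$ around the origin whenever needed. Let $i$ be the inclusion of the fiber of $P$ over the origin.

\begin{corollary}\label{cor:average}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item Over $\B^\circ$ we have $\Dol A^k(M)\cong H^k\sA(\Dol M)$ for all $k$.
\item There is a complex $\Q=(\M^{-1}\otimes K_\Sigma)\oplus\Q'[1]$ on $\Sigma$, with $\Q'$ a sheaf, such that
\[
Li^*\sA(\Theta\otimes\cH)\cong\Theta\otimes R\pr_*\big(m^*Li^*\cH\otimes\Q\big).
\]
\item $\Dol B(M)\cong H^1\big(Li^*\sA(\Dol M)\big)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The direct image along $C$ depends only on a neighborhood of the zero section of $T^*C$. So (a) follows from Proposition \ref{prop:punctures}, Theorem \ref{thm:package}(iii), and the properness of $C$ and of the components of $P$ over $\B^\circ$.

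For (b), use base change and Proposition \ref{prop:classical}(c). They give the formula with $\Q$ the product of $\kappa$ and the direct image of $\cL'\otimes[\O\to K]$ from the fiber of $\Xi$ over the origin. On that fiber the zero scheme of $y-y'$ is the diagonal. Hence $\Q$ lies in degrees $-1$ and $0$, and
\[
H^0\Q=\kappa\otimes\cL'\otimes\pi^*K=\M^{-1}\otimes K_\Sigma .
\]
A complex on a smooth curve is the sum of its shifted cohomology sheaves.

For (c), $\sA(\Dol M)$ has no cohomology above degree one, so $H^1$ commutes with restriction to the fiber. By Lemma \ref{lem:support}, that restriction does not change $\Dol B(M)$.
\end{proof}

\subsection{Constructing the eigensheaf}

\subsubsection{}
We begin with a module supported on one bundle.

\begin{lemma}\label{lem:delta}
There is a semisimple twisted module $\delta$ on $\Bun^0$ such that, over $\B^\circ$, the sheaf $\Dol\delta$ is a line bundle on the zero section of $P$.
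\end{lemma}

\begin{proof}
Let $(E_0,F,\phi_0)$ be the point of $\Higgs$ given by $\O_\Sigma$, and let $R=\operatorname{End}(E_0,F)$. An element $h\in R$ acts on the graded pieces by some $(h_j)\in\operatorname{Lie}\TT$. The residue theorem gives
\[
\langle a,h\rangle=\sum_s\res_s\tr(\phi_0h)=0 .
\]
If $h$ is an idempotent of rank $r$, then at each $s$ exactly $r$ of the $h_j$ are $1$ and the others are $0$. By (G2), $r$ is $0$ or $n$. So $R$ is a local algebra.

If $h$ is in its radical, the $h_j$ vanish at the points of $S$. Since $c$ and $a$ differ only in their residues, $\langle c,h\rangle=\langle a,h\rangle=0$. We also have $\langle c,1\rangle=0$. So $\E_c$ is trivial on $R^\times$ and descends to the stack $[\TT/R^\times]$. This stack is the locally closed substack of $\tBun$ lying over the point $(E_0,F)$. Let $\delta$ be the minimal extension.

Every bundle in the closure of this point has a nonzero section. The only line bundle in $J^0$ with a nonzero section is $\O_\Sigma$. So $J^0$ lies over the open set in which $[\TT/R^\times]$ is closed. There, by Theorem \ref{thm:package}(i,iii), $\Dol\delta$ is a line bundle on the space of covectors that restrict to $\langle a,d\log\rangle$ along $[\TT/R^\times]$.

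This space is a torsor under the conormal bundle, so it gives a smooth $g$-dimensional subvariety of $P$. It contains $\O_\Sigma$. Each of its points is a degree zero line bundle with a section, hence trivial. So near $J^0$ it is the zero section.
\end{proof}

\begin{proposition}\label{prop:rankone}
For some $e_0$ there is a semisimple twisted module $\F_{e_0}$ with $\Dol\F_{e_0}\cong\Theta\otimes\G_{e_0}$.
\end{proposition}

\begin{proof}
Let $\alpha_d:\Sigma^d\to J^{-d}$ send $(y_1,\dots,y_d)$ to $\O(-y_1-\dots-y_d)$. By Lemma \ref{lem:delta}, $Li^*\Dol\delta$ is the skyscraper at $\O_\Sigma$. Iterating Corollary \ref{cor:average}(b) gives
\begin{equation}\label{eq:iterate}
Li^*\sA^d(\Dol\delta)\cong\Theta\otimes R\alpha_{d*}\big(\Q^{\boxtimes d}\big).
\end{equation}

Put $\delta_0=\delta$ and $\delta_d=A^0(\delta_{d-1})$. We claim that $\Dol\delta_d\cong\sA^d(\Dol\delta)$ over $\B^\circ$ for $d\le g$. Assume this for $d-1$. By Corollary \ref{cor:average}(c), $\Dol B(\delta_{d-1})$ is then $H^1$ of \eqref{eq:iterate}. For $d\leq g$ the fiber of $\alpha_d$ over a general point of $J^{-d}$ is finite or empty, so this $H^1$ is supported in dimension less than $g$. Hence $B(\delta_{d-1})=0$. By Lemma \ref{lem:support}, $A^{-1}(\delta_{d-1})=0$ as well. Corollary \ref{cor:average}(a) now gives the claim for $d$.

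Take $d=g+1$, so that $\Dol B(\delta_g)$ is $H^1$ of \eqref{eq:iterate}. The general fiber of $\alpha_d$ is a smooth curve whose quotient by the symmetric group $S_d$ is $\PP^1$. We check that it is connected. This is clear if $g=0$. Otherwise, $S_d$ and the monodromy both act transitively on its components, and the two actions commute. So the stabilizer of a component is normal in $S_d$. It contains a transposition, because the divisor $y_1=y_2$ dominates $J^{-d}$. It is therefore all of $S_d$.

By \cite[Proposition 7.6]{Kol86}, the top direct image of the canonical bundle under a surjection of smooth projective varieties with connected fibers is the canonical bundle of the target. Thus $R^1\alpha_{d*}K_{\Sigma^d}\cong\O$. One summand of $\Q^{\boxtimes d}$ is
\[
(\M^{-1}\otimes K_\Sigma)^{\boxtimes d}\cong\alpha_d^*\G_{-d}\otimes K_{\Sigma^d}.
\]
The others lie in negative degrees, and contribute to $H^1$ only where the fibers have dimension at least two. We conclude that
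\[
\Dol B(\delta_g)\cong\Theta\otimes(\G_{-g-1}\oplus\tau),
\]
with $\tau$ a torsion sheaf on $J^{-g-1}$.

It remains to remove $\tau$. Suppose $\Dol M=\Theta\otimes\cH$ for a sheaf $\cH$ on $J^e$. Taking top cohomology in Corollary \ref{cor:average} gives
\begin{equation}\label{eq:B}
\Dol B(M)\cong\Theta\otimes\sB(\cH),\qquad \sB(\cH)=R^1\pr_*\big(m^*\cH\otimes\M^{-1}\otimes K_\Sigma\big).
\end{equation}
By \eqref{eq:FM}, $\sB(\G_e)\cong\G_{e-1}$. A point $L$ lies in the support of $\sB(\tau)$ only if $L(y)$ lies in the support of $\tau$ for every $y\in\Sigma$. Since $\Sigma$ generates its Jacobian, adding $\Sigma$ to a proper irreducible subvariety raises its dimension. So $\sB$ lowers the dimension of the support of a nonzero torsion sheaf. Finitely many further applications of $B$ therefore give the required module.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(a,b)}]
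For $e\le e_0$ put $\F_{e-1}=B(\F_e)$. By \eqref{eq:B}, $\Dol\F_e\cong\Theta\otimes\G_e$ for all $e\leq e_0$. The Higgs sheaf of a submodule of $\F_e$ is locally a direct summand of this line bundle. As $J^e$ is connected, it is zero or everything. So $\F_e$ is simple, by Theorem \ref{thm:package}(iv).

By Proposition \ref{prop:classical}, \eqref{eq:kappa} and \eqref{eq:FM},
\[
q_+p^*\Dol\F_e\cong(\Theta\otimes\G_{e-1})\boxtimes(\M\otimes\kappa)\cong\Dol(\F_{e-1}\boxtimes\sigma)
\]
over $C^\circ$. Hence $\sH(\F_e)$ is concentrated in degree zero and has the same characteristic cycle as $\F_{e-1}\boxtimes\sigma$. The embedding of Lemma \ref{lem:support} is therefore an isomorphism:
\[
\sH(\F_e)\cong\F_{e-1}\boxtimes\sigma\qquad(e\le e_0).
\]

We pass to the other Hecke functors as in \cite[\S1]{FGV02}. The $k$th iterate of $\sH$ carries an $S_k$-equivariant structure. The sign component of its restriction to the diagonal is $\sH_k$, which is zero for $k>n$. On the simple module $\F_{e-k}\boxtimes\sigma^{\boxtimes k}$, each adjacent transposition acts by a sign times the permutation of the factors. The braid relations force these signs to agree. If they were negative, the case $k=n+1$ would give $\F_{e-n-1}\boxtimes\operatorname{Sym}^{n+1}\sigma=0$, which is false. So they are positive, and $\sH_k(\F_e)\cong\F_{e-k}\boxtimes\Lambda^k\sigma$.

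Fix $x_0\in C^\circ$, and let $\beta$ be the automorphism $E\mapsto E(x_0)$ of $\tBun$. The case $k=n$ gives $\beta^*\F_e\cong\F_{e-n}$ for $e\leq e_0$. Use this relation to define $\F_e$ for $e>e_0$. As $\beta^*$ commutes with the Hecke functors, (b) holds for all $e$. On the Hitchin fiber $\beta$ is a translation, so $\beta^*\G_e\cong\G_{e-n}$. It multiplies the two determinants in $\Theta$ by $\det E_{x_0}$ and $(\det E_{x_0})^n$, up to constant lines, so $\beta^*\Theta\cong\Theta$. Thus (a) holds for all $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(c)}]
Since $\sigma$ is simple, $B(M_e)\cong M_{e-1}$. By Lemma \ref{lem:support}, $\Dol M_e=\Theta\otimes\cH_e$ for a sheaf $\cH_e$ on $J^e$.

Apply $\Dol$ to the Hecke equation. By Proposition \ref{prop:classical}, translation by any point of $\Sigma$ over $C^\circ$ pulls $\cH_e$ back to $\cH_{e-1}$. Differences of such points generate the Jacobian. So $\cH_e$ is a translation invariant vector bundle, of a rank $r$ independent of $e$. The bundle $\mathcal U=\cH_e^\vee\otimes\G_e$ is then an iterated extension of line bundles in $\Pic^0(J^e)$ \cite{Muk78}.

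By \eqref{eq:B}, $\sB(\cH_e)\cong\cH_{e-1}$ also has rank $r$. By Serre duality, the restriction of $\mathcal U$ along an Abel map $\Sigma\to J^e$ has $r$ independent sections. This restriction is semistable of degree zero and rank $r$, so it is trivial. Restriction along an Abel map is bijective on $\Pic^0$ and on $H^1(\O)$. Induction on $r$ then shows that $\mathcal U$ is trivial, that is, $\cH_e\cong\G_e^{\oplus r}$.
\end{proof}

\begin{thebibliography}{GaRa24}

\bibitem[Ari01]{Ari01} D. Arinkin, \emph{Orthogonality of natural sheaves on moduli stacks of $SL(2)$-bundles with connections on $\PP^1$ minus $4$ points}, Selecta Math. \textbf{7} (2001).

\bibitem[BB04]{BB04} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. \textbf{140} (2004).

\bibitem[BeBr07]{BeBr07} R. Bezrukavnikov and A. Braverman, \emph{Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. \textbf{3} (2007).

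\bibitem[BNR89]{BNR89} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. \textbf{398} (1989).

\bibitem[DP09]{DP09} R. Donagi and T. Pantev, \emph{Geometric Langlands and non-abelian Hodge theory}, Surveys in Differential Geometry XIII, International Press, 2009.

\bibitem[DP12]{DP12} R. Donagi and T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem[DP19]{DP19} R. Donagi and T. Pantev, \emph{Parabolic Hecke eigensheaves}, arXiv:1910.02357.

\bibitem[DPS16]{DPS16} R. Donagi, T. Pantev and C. Simpson, \emph{Direct images in non abelian Hodge theory}, arXiv:1612.06388.

\bibitem[DPS24]{DPS24} R. Donagi, T. Pantev and C. Simpson, \emph{Twistor Hecke eigensheaves in genus $2$}, arXiv:2403.17045.

\bibitem[Dri87]{Dri87} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the Galois group of a global field of characteristic $p$ and automorphic forms on $GL(2)$}, J. Soviet Math. \textbf{36} (1987).

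\bibitem[F\ae24]{Fae24} J. F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FGV02]{FGV02} E. Frenkel, D. Gaitsgory and K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[Gai04]{Gai04} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. \textbf{160} (2004).

\bibitem[GaRa24]{GaRa24} D. Gaitsgory and S. Raskin, \emph{Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599, and its sequels.

\bibitem[Gar15]{Gar15} A. Garc\'{\i}a-Raboso, \emph{A twisted nonabelian Hodge correspondence}, arXiv preprint, January 2015.

\bibitem[GW08]{GW08} S. Gukov and E. Witten, \emph{Gauge theory, ramification, and the geometric Langlands program}, Current Developments in Mathematics 2006, International Press, 2008.

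\bibitem[Hei04]{Hei04} J. Heinloth, \emph{Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems}, Ann. Inst. Fourier \textbf{54} (2004).

\bibitem[Kol86]{Kol86} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986).

\bibitem[Moc11]{Moc11} T. Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011); arXiv:0803.1344.

\bibitem[Moc15]{Moc15} T. Mochizuki, \emph{Mixed twistor $D$-modules}, Lecture Notes in Math. \textbf{2125}, Springer, 2015.

\bibitem[Muk78]{Muk78} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. \textbf{18} (1978).

\bibitem[Sab05]{Sab05} C. Sabbah, \emph{Polarizable twistor $D$-modules}, Ast\'erisque \textbf{300} (2005); arXiv:math/0503038.

\bibitem[Sim90]{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. \textbf{3} (1990).

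\bibitem[Wit08]{Wit08} E. Witten, \emph{Gauge theory and wild ramification}, Anal. Appl. \textbf{6} (2008).

\bibitem[Yun14]{Yun14} Z. Yun, \emph{Rigidity in automorphic representations and local systems}, arXiv:1405.3035.

\bibitem[Zhu17]{Zhu17} X. Zhu, \emph{Frenkel--Gross' irregular connection and Heinloth--Ng\^o--Yun's are the same}, Selecta Math. \textbf{23} (2017); arXiv:1603.05796.

\end{thebibliography}

\end{document}
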